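\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\id{\mathrm{id}}
\def\DC{\mathrm{DC}}

\begin{document}

\title[KAM stability of elliptic equilibria]{KAM stability of elliptic equilibria without twist or Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the question, going back to Herman, whether invariant tori have density one at a non-resonant elliptic equilibrium when no twist is assumed. We prove that they do for every polynomial, algebraic or Noetherian Hamiltonian whose frequency ratios are algebraically independent, in any number of degrees of freedom. The frequencies may be Liouville. The proof shows that a linear relation in the Birkhoff frequency map cancels the corresponding poles of the Lindstedt series. For three degrees of freedom, any such relation makes the system analytically integrable.
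\end{abstract}

\maketitle
\tableofcontents

\part{Introduction and main results}

\section{The KAM stability problem}

This paper deals with real analytic Hamiltonians near the origin of $\R^{2n}$, $n\geq2$, of the form
\begin{equation}\label{form}
H(\xi)=\omega\cdot I+O(|\xi|^3),\qquad \xi=(q,p),\qquad I_j=\tfrac12(q_j^2+p_j^2),
\end{equation}
where $\omega$ is \emph{non-resonant}: $k\cdot\omega\neq0$ for all $k\in\Z^n\setminus\{0\}$. A \emph{quasi-periodic torus} is a real analytic invariant Lagrangian torus on which the flow is analytically conjugate to a non-resonant linear flow. The origin is \emph{KAM stable} if the union of these tori has Lebesgue density one at $0$.

\medskip
\noindent{\bf Question.} {\it Is the origin KAM stable when no non-degeneracy condition is imposed on $H$?}
\medskip

For Diophantine $\omega$, with Diophantine tori, this is the density form of a conjecture of Herman \cite{He}. The Diophantine and Liouville cases are both raised in \cite[\S1]{EFK} and \cite[\S4.2]{FK}. In the Liouville case one cannot ask for Diophantine tori, as $H=\omega\cdot I$ shows.

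Let $B(I)$ be the Birkhoff normal form of $H$. It is called \emph{degenerate} if $\gamma\cdot\nabla B\equiv0$ for some $\gamma\in\R^n\setminus\{0\}$. Eliasson, Fayad and Krikorian \cite{EFK} proved KAM stability when $B$ is non-degenerate. R\"ussmann \cite{Ru1} proved integrability when $\omega$ is Diophantine and $B$ is a function of $\omega\cdot I$. For Diophantine $\omega$ and arbitrary $B$, a recent preprint of Yuan \cite{Yu} gives tori of positive measure, with no assertion on their density. A density statement was announced earlier in \cite{Ga}, but the later works \cite{FK,Yu} treat even positive measure as unproved. For Liouville $\omega$ and degenerate $B$ we know of no general positive result.

The degenerate case presents two difficulties. First, a linear relation between the formal frequencies may fail for the true ones. Near a Lagrangian torus this leads to an analytic counterexample, due to Si (see \cite[\S1.2]{Yu}). Second, the subspace in which the formal frequencies move may contain no Diophantine vector, and then the usual KAM iteration has no frequency at which to converge. The Liouville constructions of Farr\'e and Fayad \cite{FF} for tori, and of Berger \cite{Be} for fixed points of maps, indicate that analyticity alone is not enough.

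It is therefore natural to ask what happens for Hamiltonians given by a finite formula, such as those of mechanics.

\section{Main results}

A real analytic germ $H$ is \emph{Noetherian} if it is the first component of a real analytic germ $Y=(Y_1,\dots,Y_m)$ satisfying
\begin{equation}\label{noeth}
\partial Y/\partial\xi_i=P_i(\xi,Y),\qquad i=1,\dots,2n,
\end{equation}
where the $P_i$ are polynomial maps with arbitrary real coefficients. This class contains the polynomials and the exponential and trigonometric functions. It is stable under sums, products, compositions and inversion of non-vanishing germs. It also contains all algebraic analytic germs, by the Artin--Mazur theorem \cite[\S8.4]{BCR}.

\begin{theorem}\label{main1}
Let $H$ be a Noetherian Hamiltonian of the form \eqref{form}. Assume that $\omega_2/\omega_1,\dots,\omega_n/\omega_1$ are algebraically independent over $\Q$. Then the origin is KAM stable. More precisely, for every $a>0$, quasi-periodic tori cover the ball of radius $r$ up to a set of measure $O(r^{2n+a})$. If $\omega$ is Diophantine, the same holds with Diophantine tori.
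\end{theorem}

The hypothesis concerns only the quadratic part. It excludes a fixed countable union of algebraic hypersurfaces, whatever the degree and the coefficients of $H$. The theorem thus applies to almost every Diophantine vector and to a residual set of Liouville vectors.

For arbitrary analytic Hamiltonians we have a version in families.

\begin{theorem}\label{main2}
Let $\mathcal O\subset\R^n$ be open and connected, and let $H_\omega=\omega\cdot I+O(|\xi|^3)$ be real analytic in $(\omega,\xi)$ near $\mathcal O\times\{0\}$. There is a real analytic function $D\not\equiv0$ on $\mathcal O$ such that the conclusions of Theorem \ref{main1} hold for $H_\omega$ whenever $\omega$ is non-resonant and $D(\omega)\neq0$.
\end{theorem}

For example, if $P=O(|\xi|^3)$ is any analytic germ, the non-resonant $\omega$ for which $\omega\cdot I+P$ is not KAM stable lie in a proper analytic subset.

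A relation involving enough frequencies has a stronger consequence.

\begin{theorem}\label{main3}
Let $H$ be as in Theorem \ref{main1}, or let $H=H_\omega$ be as in Theorem \ref{main2} with $\omega$ non-resonant and $D(\omega)\ne0$. Assume that $\gamma\cdot\nabla B\equiv0$ for some $\gamma\in\R^n$ with at most one zero coordinate. Then $H$ has $n$ commuting real analytic first integrals $J_j=I_j+O(|\xi|^3)$. In particular the origin is Lyapunov stable.
\end{theorem}

By Ito's theorem \cite{It}, such integrals make $H$ analytically conjugate to $B$. R\"ussmann's theorem needs $n-1$ relations and an arithmetic condition for this conclusion. Here one relation suffices.

Since $\gamma\cdot\omega=0$, a non-zero $\gamma$ has at least two non-zero coordinates. We deduce:

\begin{cor}
Let $n=3$ and let $H$ be as in Theorem \ref{main1}. Then either $B$ is non-degenerate or $H$ is analytically integrable.
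\end{cor}

The proofs place $H$ in a family, parametrized by its frequencies, along which the degeneracy persists. We then use the parameter as a counterterm, in the manner of Moser \cite{Mo}, \'Ecalle and Vallet \cite{EV} and \cite{EFK}. Reading resonances as poles in a parameter goes back to Poincar\'e, and de la Llave \cite{Ll} studied what follows when Poincar\'e's obstructions vanish. Potential theory in a parameter was applied to Birkhoff series by P\'erez-Marco \cite{PM}. The new point is that degeneracy forces poles to cancel, and that the frequency map always moves across the resonances which remain.

\section{Plan of the paper}

Part \ref{series} introduces the Lindstedt series of a family and proves the cancellation of poles. Part \ref{conv} deduces estimates for this series at frequencies which need not be Diophantine. Part \ref{proofs} contains the proofs of the three theorems, and Part \ref{persp} describes what is left open. The Newton iteration is given in the Appendix.

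\part{The Lindstedt series of a degenerate family}\label{series}

\section{Normal forms and unfoldings}

We use the coordinates $z=(x,y)$, where $x_j=(q_j-ip_j)/\sqrt2$ and $y_j=(q_j+ip_j)/\sqrt2$. Then $I_j=x_jy_j$ and the real phase space is $\{y=\bar x\}$. We set
\[
X_f=\sum_j\big(\partial_{y_j}f\,\partial_{x_j}-\partial_{x_j}f\,\partial_{y_j}\big),\qquad
L_\nu=X_{\nu\cdot I}=\sum_j\nu_j(x_j\partial_{x_j}-y_j\partial_{y_j}).
\]
The Hamiltonian flow of $H$ is the flow of $iX_H$. The \emph{weight} of $x^\alpha y^\beta$ is $\alpha-\beta\in\Z^n$, and $L_\nu$ multiplies a monomial of weight $k$ by $k\cdot\nu$. The symbol $\nabla$ denotes the gradient in $I$. If $f$ has weight $k$ and $g$ has weight $-k$, then $fg$ is a function of $I$, and a computation on monomials gives
\begin{equation}\label{bracket}
X_fg=-k\cdot\nabla(fg).
\end{equation}

From now on $\omega^0$ denotes the frequency vector of the given Hamiltonian $H$.

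\begin{dfn}
We put $\Gamma=\{\gamma\in\R^n:\gamma\cdot\nabla B\equiv0\}$ and $\Lambda=\Gamma^\perp$. We denote by $S$ the set of indices $j$ such that $\gamma_j\neq0$ for some $\gamma\in\Gamma$, by $T$ its complement, and by $\Z^T$ the set of integer vectors supported in $T$.
\end{dfn}

The space $\Lambda$ is spanned by the Taylor coefficients of $\nabla B$, and
\begin{equation}\label{incl}
\omega^0\in\Lambda,\qquad \Z^T\subset\Lambda.
\end{equation}

An \emph{unfolding} of $H$ is a function $H_\omega(z)=\omega\cdot I+O(|z|^3)$ with $H_{\omega^0}=H$, holomorphic for $z$ near $0$ and $\omega$ in a ball $U\subset\C^n$ centered at $\omega^0$, and real for real arguments. For non-resonant $\omega\in U$, Birkhoff's algorithm gives a formal symplectic map $\Psi_\omega=\id+O(|z|^2)$ with $H_\omega\circ\Psi_\omega=B_\omega(I)$. The series $B_\omega$ does not depend on the choice of $\Psi_\omega$. The coefficients of both series are polynomials in those of $H_\omega$ and in the quantities $1/(k\cdot\omega)$.

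\begin{dfn}
An unfolding \emph{preserves the degeneracy} if there are holomorphic maps $\gamma^1,\dots,\gamma^d:U\to\C^n$ whose values at $\omega^0$ form a basis of $\Gamma$, and such that
\begin{equation}\label{deg}
\gamma^h(\omega)\cdot\nabla B_\omega\equiv0,\qquad h=1,\dots,d,
\end{equation}
for all non-resonant $\omega\in U$.
\end{dfn}

Throughout Parts \ref{series} and \ref{conv} we fix such an unfolding. Shrinking $U$, we assume:
\begin{itemize}
\item[(U1)] for each $j\in S$, one of the functions $\gamma^h_j$ has no zero in $U$;
\item[(U2)] $k\cdot\omega\neq0$ on $U$ for all non-zero $k\in\{-1,0,1\}^n$.
\end{itemize}

\section{The Lindstedt series}

Given $\nu\in U$, we look for formal series $\Omega(I)=\nu+O(|I|)$ and $\Phi(z)=z+O(|z|^2)$ such that
\begin{equation}\label{lind}
L_\nu\Phi(z)=X_{H_\omega}(\Phi(z))\Big|_{\omega=\Omega(I(z))}.
\end{equation}
When these series converge and are real, $\Phi$ maps the torus $\{I=c\}$ to an invariant torus of $H_{\Omega(c)}$ with frequency $\nu$.

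Let $R_\theta$ be the rotation $(x_j,y_j)\mapsto(e^{i\theta_j}x_j,e^{-i\theta_j}y_j)$, and let $\langle\Phi\rangle$ be the mean of $R_\theta^{-1}\circ\Phi\circ R_\theta$ over $\theta$. A solution is \emph{normalized} if $\langle\Phi\rangle=\id$. For any solution, the map $g=\langle\Phi\rangle^{-1}$ commutes with all $R_\theta$. Hence $I\circ g$ is a function of $I$, and
\begin{equation}\label{renorm}
(\Omega\circ I\circ g,\ \Phi\circ g)
\end{equation}
is a normalized solution.

\begin{lem}\label{formal}
For non-resonant $\nu\in U$, equation \eqref{lind} has a unique normalized solution $(\Omega(\nu,I),\Phi(\nu,z))$. It is real for real $\nu$, and
\begin{equation}\label{exact}
\gamma^h(\Omega(\nu,I))\cdot\nu=0,\qquad h=1,\dots,d.
\end{equation}
Its terms of degree $N$ in $z$ are meromorphic in $\nu\in U$, with poles only on the hyperplanes $k\cdot\nu=0$, $0<|k|\leq N+2$.
\end{lem}

\begin{proof}
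Define $\Omega$ by solving $\nabla B_\omega(I)=\nu$ formally for $\omega$, and put $\Phi(z)=\Psi_{\Omega(I(z))}(z)$. As $L_\nu I=0$, this pair solves \eqref{lind}. It satisfies \eqref{exact} by \eqref{deg}. We normalize it by \eqref{renorm}, which preserves \eqref{exact} and reality. The terms of degree $N$ involve only the normalization of $H_\omega$ up to degree $N+2$, which gives the assertion on poles.

For uniqueness, consider two normalized solutions. Suppose that their maps $\Phi$ agree below degree $N$ and that their maps $\Omega$ agree below degree $N-1$. Let $\varphi$ be the difference of the $x_j$-components of $\Phi$ in degree $N$, and $\mu$ the difference of the $\Omega_j$ in degree $N-1$. Then \eqref{lind} gives
\[
(L_\nu-\nu_j)\varphi=\mu\,x_j.
\]
The right side has the weight of $x_j$, and $\varphi$ has no term of this weight. Hence $\mu=\varphi=0$. The $y_j$-components are treated in the same way.
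\end{proof}

We call this solution the \emph{Lindstedt series}. The proof also shows that a normalized solution of \eqref{lind} modulo $O(|z|^N)$ agrees with it up to degree $N-2$.

\section{The Fundamental Lemma and the cancellation of poles}

The main property of the Lindstedt series is the following.

\begin{prop}\label{nopole}
The terms of degree $N$ of the Lindstedt series extend holomorphically to the complement in $U$ of the hyperplanes $k\cdot\nu=0$ with $k\in\Z^T$ and $0<|k|\leq N+2$.
\end{prop}

It rests on the next lemma. The proof uses the fact that, for a real Hamiltonian, the lowest resonant terms enter the normal form through a sum of squares. In one degree of freedom, Cresson and Palafox \cite{CP} use this positivity to rule out isochronous centers.

\begin{lem}[Fundamental Lemma]\label{fund}
Let $k\in\Z^n\setminus\Z^T$ be primitive, and let $\omega^*\in U$ be a real point whose set of resonances is exactly $\Z k$. For every $N\geq3$ there is a formal symplectic map $\Psi'_\omega=\id+O(|z|^2)$, with coefficients holomorphic near $\omega^*$, such that $H_\omega\circ\Psi'_\omega$ is a function of $I$ modulo $O(|z|^{N+1})$.
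\end{lem}

\begin{proof}
We first remove all monomials of degree at most $2N$ whose weight is not in $\Z k$. This transformation is real, and holomorphic near $\omega^*$. The Hamiltonian becomes
\[
\mathcal H=\mathcal B(\omega,I)+\sum_{l\neq0}R_l+O(|z|^{2N+1}),
\]
where $R_l$ is a polynomial of weight $lk$. If no $R_l$ has a term of degree at most $N$, we are done. Otherwise let $m\in[3,N]$ be the lowest degree which occurs, and let $R_{l,m}$ be the part of degree $m$ of $R_l$.

It suffices to prove that every $R_{l,m}$ vanishes on $\Pi=\{k\cdot\omega=0\}$ near $\omega^*$. Indeed, $\chi_m=\sum_lR_{l,m}/(l\,k\cdot\omega)$ is then holomorphic near $\omega^*$. The real transformation $\exp X_{\chi_m}$ preserves the above form of $\mathcal H$ and increases $m$, so we conclude by induction.

\medskip
{\bf Step 1: the first pole of the normal form.} For non-resonant $\omega$ near $\omega^*$, consider the formal series $\chi=\sum_lR_l/(l\,k\cdot\nabla\mathcal B)$. It satisfies $X_\chi\mathcal B=-\sum_lR_l$. Since $3m-4\geq2m-1$,
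\[
\mathcal H\circ\exp X_\chi=\mathcal B+\tfrac12X_{\chi_m}\Big(\sum_lR_{l,m}\Big)+O(|z|^{2m-1}).
\]
We take the terms of weight zero and use \eqref{bracket}. The part of $B_\omega$ of degree $2m-2$ in $z$ is
\begin{equation}\label{pole}
\mathcal B_{2m-2}-\frac{k\cdot\nabla F}{k\cdot\omega},\qquad F=\sum_{l>0}R_{l,m}R_{-l,m}.
\end{equation}
Choose $j\in S$ with $k_j\ne0$. By (U1), choose $\gamma$ among the $\gamma^h$ so that $\gamma_j$ has no zero. Equations \eqref{deg} and \eqref{pole} give
\[
(\gamma\cdot\nabla)(k\cdot\nabla)F=(k\cdot\omega)\,\gamma\cdot\nabla\mathcal B_{2m-2}.
\]
Both sides are holomorphic near $\omega^*$. Therefore
\begin{equation}\label{wave}
(\gamma\cdot\nabla)(k\cdot\nabla)F=0\quad\text{for }\omega\in\Pi\text{ near }\omega^*.
\end{equation}

{\bf Step 2: $F$ vanishes on $\Pi$.} Fix such an $\omega$ and suppose that $F\neq0$. The polynomial $F$ is divisible by $\prod_iI_i^{|k_i|}$. By (U2) there is an index $i$ with $|k_i|\geq2$. Write $F=I_i^eG+O(I_i^{e+1})$, where $e\geq2$ and $G\ne0$ does not depend on $I_i$.

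If $\gamma_i\neq0$, the coefficient of $I_i^{e-2}$ in \eqref{wave} is $e(e-1)\gamma_ik_iG\neq0$. If $\gamma_i=0$, then $i\neq j$, and the coefficient of $I_i^{e-1}$ is $ek_i\,\gamma\cdot\nabla G$. In that case $G$ is divisible by $I_j$ and $\gamma_j\neq0$, so the lowest power of $I_j$ in $G$ shows that $\gamma\cdot\nabla G\neq0$. Both cases contradict \eqref{wave}.

\medskip
{\bf Step 3: positivity.} For real $\omega$ and $y=\bar x$ we have $F=\sum_{l>0}|R_{l,m}|^2$ and $R_{-l,m}=\overline{R_{l,m}}$. Hence all the $R_{l,m}$ vanish at the real points of $\Pi$ near $\omega^*$, and thus on $\Pi$ near $\omega^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nopole}]
Let $k\notin\Z^T$ be primitive, and suppose that $\Pi=\{k\cdot\nu=0\}$ meets $U$. Taking real parts, we see that it meets $U\cap\R^n$. Almost every real point $\omega^*$ of $\Pi\cap U$ has $\Z k$ as its set of resonances.

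Near such a point we repeat the construction of Lemma \ref{formal} with $\Psi'_\omega$ in place of $\Psi_\omega$. This gives a normalized solution modulo any prescribed order, with holomorphic coefficients. By uniqueness, each coefficient of the Lindstedt series is holomorphic near $\omega^*$. As $\Pi\cap U$ is connected, no coefficient has a pole along $\Pi$.
\end{proof}

\part{Convergence of the Lindstedt series}\label{conv}

\section{Diophantine frequencies}

Fix an integer $Q\geq1$. We shrink $U$ and normalize the unfolding up to degree $2Q$, so that
\[
H_\omega=B^Q(\omega,I)+O(|z|^{2Q+1}).
\]
The change of variables is real analytic and symplectic. It leaves $B_\omega$ unchanged, so Part \ref{series} applies to the new unfolding.

Let $U_t$ be the ball of radius $t\delta$ centered at $\omega^0$, where $\delta$ is chosen so that $U_5\subset U$. For $\nu\in U_4$ and small $I$, let $\omega=\Omega^0(\nu,I)=\nu+O(|I|)$ be the holomorphic solution of $\nabla B^Q(\omega,I)=\nu$. We denote by $\Delta_N(\nu,z)$ the part of degree $N$ in $z$ of $(\Omega-\Omega^0,\Phi-\id)$. We also set
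\[
\DC(\kappa,\tau)=\{\nu\in\C^n:|k\cdot\nu|\geq\kappa|k|^{-\tau}\text{ for all }k\in\Z^n\setminus\{0\}\}.
\]
Constants denoted by $C$ may depend on the unfolding, on $Q$ and on the exponents. They do not depend on $r$, $\kappa$, $\nu$ or $N$.

\begin{lem}\label{kam}
For each $\tau_1\geq1$ there is an exponent $A$, depending only on $n$ and $\tau_1$, with the following property. Let $0<\kappa<1$, and assume that $\kappa^{-A}r^{2Q-1}$ is small enough. For every $\nu\in U_3\cap\DC(\kappa,\tau_1)$ the Lindstedt series converges on $\{|z|<4r\}$, and there
\[
|\Omega-\Omega^0|+|\Phi-\id|\leq C\kappa^{-A}r^{2Q-1}.
\]
\end{lem}

This is a counterterm theorem of classical type. We need it for complex $\nu$, so we prove it in Appendix \ref{newton}.

\section{Arbitrary frequencies in the degenerate directions}

The maximum principle now removes the small divisor conditions which do not correspond to poles.

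\begin{prop}\label{bound}
Let $\tau\geq1$, and let $A$ be the exponent of Lemma \ref{kam} for $\tau_1=\tau+2n+1$. Let $0<\kappa<1$, and assume that $\kappa^{-A}r^{2Q-1}$ is small enough. If $\nu\in U_2$ satisfies
\begin{equation}\label{partial}
|k\cdot\nu|\geq\tfrac14\kappa|k|^{-\tau}\quad\text{for all }k\in\Z^T\text{ with }0<|k|\leq N+2,
\end{equation}
then $|\Delta_N(\nu,z)|\leq C2^{-N}\kappa^{-A}r^{2Q-1}$ for $|z|\leq2r$.
\end{prop}

\begin{proof}
Let $c_0\in(0,1/8)$ be a constant, chosen below, and put $K=N+2$. By Lemma \ref{kam} and Cauchy's inequality, the estimate holds for $\nu\in U_3\cap\DC(c_0\kappa,\tau_1)$.

Fix $v\in\R^n$ with $\|v\|\leq\min(1,\delta/2)$ and $|k\cdot v|\geq b|k|^{-n}$ for some $b>0$ and all $k\neq0$. Write $v=v_S+v_T$ according to the partition of the indices. Let $v'$ be $v_S$ or $v_T$, and let $k\cdot v'\neq0$, so that $|k\cdot v'|\geq b|k|^{-n}$. For any $\nu'$, the inequality
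\begin{equation}\label{circle}
|k\cdot(\nu'+\zeta v')|\geq c_0\kappa|k|^{-\tau_1}
\end{equation}
holds on the whole circle $|\zeta|=t$, unless $t$ lies in an interval of length at most $2b^{-1}c_0\kappa|k|^{n-\tau_1}$. We use this twice. A step is omitted if the corresponding set of indices is empty.

\medskip
{\bf The direction $v_T$.} Put $t_0=\kappa K^{-\tau-1}/8$. On the disc $\{\nu+\zeta v_T:|\zeta|\leq t_0\}$, condition \eqref{partial} holds with $1/8$ in place of $1/4$. By Proposition \ref{nopole}, $\Delta_N$ is holomorphic near this disc. The vectors $k\in\Z^T$ with $|k|>K$ exclude radii of total length at most $Cc_0\kappa K^{2n-\tau_1}$. This is less than $t_0$ if $c_0$ is small. Hence there is a radius $t\in(0,t_0)$ for which \eqref{circle} holds for all non-zero $k\in\Z^T$. By the maximum principle it suffices to bound $\Delta_N$ at each point $\nu'$ of that circle.

\medskip
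{\bf The direction $v_S$.} On the disc $\{\nu'+\zeta v_S:|\zeta|\leq1\}\subset U_3$, the divisors with $k\in\Z^T$ are constant. So $\Delta_N$ is holomorphic near this disc too. The vectors $k\notin\Z^T$ exclude radii of total length at most $Cc_0$, which is less than $1$ if $c_0$ is small. Hence some circle centered at $\nu'$ lies in $\DC(c_0\kappa,\tau_1)$, and the maximum principle gives the bound at $\nu'$.
\end{proof}

\part{Proof of the main results}\label{proofs}

\section{Construction of the tori}

\begin{prop}\label{tori}
If $H$ has an unfolding which preserves the degeneracy, then the conclusions of Theorem \ref{main1} hold for $H$.
\end{prop}

\begin{proof}
Choose $\ell\geq1$ such that the Taylor coefficients of $\nabla B$ of degree at most $\ell$ span $\Lambda$. Fix $a>0$ and put
\[
\tau=(n+1)\ell,\qquad\kappa=r^{\ell(a+2)}.
\]
The exponent $A$ of Proposition \ref{bound} does not depend on $Q$. We may therefore choose $Q\geq\ell+1$ so large that
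\begin{equation}\label{choice}
\kappa^{-A-\ell-1}r^{2Q-2\ell-3}\leq r\qquad(0<r<1).
\end{equation}
We work in the corresponding coordinates of Part \ref{conv}, which does not affect the conclusion, and we take $r$ small.

\medskip
{\bf Step 1: a smooth interpolation.} Let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $[-1/2,1/2]$ and to $1$ outside $(-1,1)$. For real $\nu\in U_1$ put
\[
\psi_N(\nu)=\prod_{\substack{k\in\Z^T\\0<|k|\leq N+2}}\psi\big(\kappa^{-1}|k|^\tau k\cdot\nu\big),\qquad
(\widetilde\Omega,\widetilde\Phi)=(\Omega^0,\id)+\sum_N\psi_N\Delta_N.
\]
Condition \eqref{partial} holds on the complex neighborhood of radius $\frac14\kappa(N+2)^{-\tau-1}$ of the support of $\psi_N$. We apply Proposition \ref{bound} and Cauchy's inequalities, for $|z|\leq3r/2$. Each derivative in $\nu$ costs a factor $\kappa^{-1}$ and a fixed power of $N+2$. Each derivative in $z$, or in $I$ for the component $\Omega$, costs at most $Cr^{-2}$. By \eqref{choice},
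\begin{equation}\label{close}
\|\widetilde\Omega-\Omega^0\|_{C^{\ell+1}}+\|\widetilde\Phi-\id\|_{C^{\ell+1}}\leq Cr,
\end{equation}
where the norms are taken in $(\nu,I)$ and in $(\nu,z)$ respectively.

Let $\mathcal D$ be the set of real $\nu\in U_1$ such that $|k\cdot\nu|\geq\kappa|k|^{-\tau}$ for all non-zero $k\in\Z^T$. For $\nu\in\mathcal D$, all the $\psi_N$ are equal to $1$. Equations \eqref{lind} and \eqref{exact} hold at $\nu$ coefficient by coefficient, by continuity from the non-resonant points. Since the series converge, they hold as identities between the analytic functions $\widetilde\Omega(\nu,\cdot)$ and $\widetilde\Phi(\nu,\cdot)$.

\medskip
{\bf Step 2: return to $H$.} By \eqref{close} and the implicit function theorem, the equation $\widetilde\Omega(\nu,c)=\omega^0$ has a smooth solution $\nu=\nu(c)$ on the cube $[0,r^2]^n$, with
\begin{equation}\label{freq}
\|\nu-\nabla B^Q(\omega^0,\cdot)\|_{C^{\ell+1}}\leq Cr.
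\end{equation}
On the real polydisc $\{|z|\leq r\}$, define $\Theta(z)=\widetilde\Phi(\nu(I(z)),z)$. This map fixes $0$ and is $Cr$-close to the identity in the $C^1$ norm. It is thus a diffeomorphism onto its image, its Jacobian is at most $2$, and its image contains $\{|z|\leq r/2\}$.

Suppose that $\nu(c)\in\mathcal D$ and that all $c_j$ are positive. By \eqref{lind}, $\Theta(\{I=c\})$ is a real analytic invariant torus of $H$, with linear flow of frequency $\nu(c)$. By \eqref{exact}, we have $\gamma^h(\omega^0)\cdot\nu(c)=0$ for all $h$, that is,
\begin{equation}\label{inL}
\nu(c)\in\Lambda.
\end{equation}

{\bf Step 3: measure.} By the choice of $\ell$ and compactness, there is $b\in(0,1)$ with the following property. For each unit vector $\lambda\in\Lambda$ there are an integer $m\in[0,\ell]$ and a unit vector $e$ such that $|\partial_e^m(\lambda\cdot\nabla B)(0)|\geq2b$. By \eqref{freq}, $|\partial_e^m(\lambda\cdot\nu)|\geq b$ on the whole cube.

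We use the sublevel estimate of Pyartli and R\"ussmann (see \cite{Ru2}): if $m\geq1$ and $|g^{(m)}|\geq b$ on an interval, then $\{|g|<t\}$ has length at most $C_m(t/b)^{1/m}$. Applied on the lines parallel to $e$, it gives
\begin{equation}\label{sublevel}
\operatorname{Leb}\{c\in[0,r^2]^n:|\lambda\cdot\nu(c)|<t\}\leq Cr^{2n-2}t^{1/\ell}\qquad(0<t<b).
\end{equation}
For $m=0$ this set is empty, so \eqref{sublevel} holds in that case too.

Let $k_\Lambda$ be the orthogonal projection on $\Lambda$ of $k\in\Z^n\setminus\{0\}$. By \eqref{incl},
\[
\|k_\Lambda\|\geq|k\cdot\omega^0|/\|\omega^0\|>0.
\]
Call $c\in(0,r^2]^n$ \emph{good} if $|k_\Lambda\cdot\nu(c)|\geq\kappa\|k_\Lambda\|\,|k|^{-\tau}$ for all $k\neq0$. By \eqref{sublevel}, the other points of the cube have measure at most
\[
Cr^{2n-2}\kappa^{1/\ell}\sum_{k\neq0}|k|^{-n-1}\leq Cr^{2n+a}.
\]

Let $c$ be good. For $k\in\Z^T$ we have $k_\Lambda=k$ by \eqref{incl}, so $\nu(c)\in\mathcal D$. Step 2 gives an invariant torus, and \eqref{inL} gives
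\[
|k\cdot\nu(c)|=|k_\Lambda\cdot\nu(c)|\geq\frac{\kappa}{\|\omega^0\|}\,\frac{|k\cdot\omega^0|}{|k|^{\tau}}\qquad(k\in\Z^n\setminus\{0\}).
\]
Thus $\nu(c)$ is non-resonant, and it is Diophantine if $\omega^0$ is. The restriction of the symplectic form to the torus is invariant under a minimal linear flow, so it has constant coefficients. Being exact, it vanishes, and the torus is Lagrangian.

Lebesgue measure on phase space is $dI\,d\theta$. Hence these tori cover $\{|z|\leq r/2\}$ up to a set of measure at most $Cr^{2n+a}$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

Consider the matrix with $n$ columns whose rows are the Taylor coefficients of $\nabla B_\omega$. We multiply each row by a product of factors $k\cdot\omega$ to clear its denominators, and we call the result $M(\omega)$. Its entries are universal polynomials, with rational coefficients, in the Taylor coefficients of $H_\omega$ in the variables $\xi$. For real non-resonant $\omega$, its kernel is the space $\Gamma$ attached to $H_\omega$.

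\begin{lem}\label{rank}
If $\operatorname{rank}M(\omega)\leq\operatorname{rank}M(\omega^0)$ for all real $\omega$ near $\omega^0$, then the unfolding preserves the degeneracy on a small ball $U$.
\end{lem}

\begin{proof}
Choose a minor of maximal size which is non-zero at $\omega^0$. All larger minors vanish for real $\omega$ near $\omega^0$, hence for complex $\omega$. Cramer's rule then gives a holomorphic basis of $\ker M(\omega)$, which is real at $\omega^0$.
\end{proof}

In Theorem \ref{main2}, the entries of $M$ are real analytic on $\mathcal O$. Let $D$ be a minor of maximal size among those which do not vanish identically. If $\omega^0$ is non-resonant and $D(\omega^0)\neq0$, then Lemma \ref{rank} and Proposition \ref{tori} apply. \qed

\section{Proof of Theorem \ref{main1}}

Multiplying $H$ by a positive constant changes neither the hypotheses nor the conclusion. We may therefore assume that $\omega^0_1,\dots,\omega^0_n$ are algebraically independent.

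Let $w^0$ be the finite list of real numbers formed by $\omega^0$, by $Y(0)$ and by the coefficients of the $P_i$ in \eqref{noeth}. Each nearby list $w$ defines an initial value and polynomial maps $P_{i,w}$. Let $Y_w(\xi)$ be the value at time $1$ of the solution of
\[
\frac{dY}{dt}=\sum_i\xi_iP_{i,w}(t\xi,Y)
\]
with this initial value. Then $Y_w(\xi)$ is real analytic near $(w^0,0)$, and $Y_{w^0}=Y$. Its Taylor coefficients in $\xi$ belong to $\Q[w]$.

Complete $\omega^0$ to a transcendence basis $\beta^0$ of the field $\Q(w^0)$, and write $\Q(w^0)=\Q(\beta^0)(\vartheta^0)$. Every rational function over $\Q$ is analytic at $\beta^0$. The real number $\vartheta^0$ is a simple root of its minimal polynomial, so it extends to a real analytic root $\vartheta(\beta)$ for $\beta$ near $\beta^0$. This defines a ring morphism from $\Q(w^0)$ to the real analytic germs at $\beta^0$, and evaluation at $\beta^0$ is a left inverse of it.

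We apply this morphism to $w^0$ and freeze the coordinates of $\beta$ other than $\omega$. We obtain a real analytic map $w(\omega)$ with $w(\omega^0)=w^0$, whose first $n$ components are $\omega$, and such that
\begin{equation}\label{transfer}
f\in\Q[w],\quad f(w^0)=0\quad\Longrightarrow\quad f(w(\omega))\equiv0.
\end{equation}

Let $H_\omega$ be the first component of $Y_{w(\omega)}$. By \eqref{transfer}, applied to the coefficients of degree at most two, $H_\omega=\omega\cdot I+O(|\xi|^3)$. So $H_\omega$ is an unfolding of $H$. By \eqref{transfer} again, every minor of $M$ which vanishes at $\omega^0$ vanishes identically. Lemma \ref{rank} and Proposition \ref{tori} finish the proof. \qed

\section{Proof of Theorem \ref{main3}}

By the two preceding sections, $H$ has an unfolding which preserves the degeneracy, after multiplication by a constant if necessary. The hypothesis says that $T$ has at most one element. As no coordinate of $\nu$ vanishes on $U$, condition \eqref{partial} holds on all of $U_2$ and for all $N$, once $\kappa$ is small.

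Fix such a $\kappa$, take $Q=\tau=1$, and then fix a small $r$. By Propositions \ref{nopole} and \ref{bound}, $\Omega$ and $\Phi$ are holomorphic on $U_2\times\{|z|<2r\}$. The equation $\Omega(\nu,I)=\omega^0$ therefore has a real analytic solution $\nu(I)$ near $I=0$. The map $\Theta(z)=\Phi(\nu(I(z)),z)$ is a real analytic diffeomorphism tangent to the identity. By \eqref{lind}, it conjugates $L_{\nu(I)}$ to $X_H$.

The functions $J_j=I_j\circ\Theta^{-1}$ are thus first integrals of $H$. Since $\omega^0$ is non-resonant, every formal first integral is a series in the formal Birkhoff actions, so the $J_j$ commute. Their sum is a positive definite first integral, which gives Lyapunov stability. \qed

\part{Conclusion and perspectives}\label{persp}

\section{Algebraically dependent frequencies}

Theorem \ref{main1} answers the Question for Noetherian Hamiltonians outside a countable union of algebraic hypersurfaces of frequencies. We do not settle it on those hypersurfaces. For $n=2$ nothing is lost, because an irrational algebraic ratio is Diophantine and \cite{EFK,Ru1} apply. For $n\geq3$, the family built from \eqref{transfer} may move the frequencies only along a proper subvariety. It then supplies too few counterterms for \eqref{lind}. Is every non-resonant elliptic equilibrium of a polynomial Hamiltonian nevertheless KAM stable?

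\section{First integrals}

The restriction on $\gamma$ in Theorem \ref{main3} cannot simply be dropped. A Hamiltonian $H'(q_1,q_2,p_1,p_2)+\omega_3I_3+\omega_4I_4$ has a degenerate normal form whether or not $H'$ is integrable. In this example the actions $I_3$ and $I_4$ are still analytic first integrals. We do not know whether, under the hypotheses of Theorem \ref{main1}, the formal Birkhoff actions indexed by $S$ always converge.

\appendix

\section{Notations}

\begin{itemize}
\item $|k|=\sum_j|k_j|$ for $k\in\Z^n$; for other vectors $|\cdot|$ is the maximum norm, and $\|\cdot\|$ is the Euclidean norm;
\item $B$, $B_\omega$: Birkhoff normal forms; $B^Q$: the truncation at degree $Q$ in $I$;
\item $\Gamma$: the linear relations satisfied by $\nabla B$; $\Lambda$: its orthogonal;
\item $S$: the indices which occur in these relations; $T$: the other indices;
\item $(\Omega,\Phi)$: the Lindstedt series.
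\end{itemize}

\section{Proof of Lemma \ref{kam}}\label{newton}

We use a Newton iteration in which the actions and the frequency shifts are extra variables, as in \cite{EFK,GS}.

\subsection{Setting}

Let $D_\rho=\{(s,c,z)\in\C^n\times\C^n\times\C^{2n}:|s|,|c|<\rho^2,\ |z|<\rho\}$, and let $\|\cdot\|_\rho$ be the supremum norm on $D_\rho$. Put $u=I-c$. Fix $\eta>0$ so small that $\nu+\eta s\in U_4$ for $\nu\in U_3$ and $|s|\leq49$. Define
\[
G(s,c,z)=r^{-2}H_{\Omega^0(\nu+\eta s,\,r^2c)}(rz).
\]
For small $r$ we have $\|G\|_7\leq C$. Hamiltonian vector fields are taken with respect to $z$ only.

For $k\in\Z^n$, let $z^{[k]}$ be the monomial of lowest degree with weight $k$. Every power series has a unique expansion
\[
f=\sum_{\alpha,\beta,k}f_{\alpha\beta k}(c)\,s^\alpha u^\beta z^{[k]}.
\]
Let $f^\flat$ be the sum of the terms which have degree at most one in $s$, degree at most one in $u$, and $(\beta,k)\neq(0,0)$. The kernel of $\flat$ is $\mathfrak n+\C[[s,c]]$, where $\mathfrak n$ is the ideal generated by the products $s_is_j$ and $u_iu_j$. We write
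\[
G=(\nu+\eta s)\cdot u+W+P,\qquad W^\flat=0,\qquad P^\flat=P.
\]
Expanding $B^Q$ at $I=c$ and using the definition of $\Omega^0$, we get $\|P\|_6\leq\varepsilon_0:=Cr^{2Q-1}$.

\subsection{The linearized equation}

For $R=R^\flat$, write $R=R'+\mu(s,c)\cdot u$, where $R'$ collects the terms with $k\neq0$. Put
\[
\chi=L_\nu^{-1}R',\qquad V_R=X_\chi-\eta^{-1}\mu\cdot\partial_s.
\]
Then $\big(V_R(G-P)\big)^\flat=-R-\mathcal MR$, where
\[
\mathcal MR=\big(\eta L_s\chi+X_W\chi+\eta^{-1}\mu\cdot\partial_sW\big)^\flat.
\]

Give each $u_j$ height one and each $s_j$ height two. We claim that $\mathcal M$ strictly increases the height.
\begin{itemize}
\item The operator $L_s$ increases it by two.
\item The part of $W$ in $\C[[s,c]]$ does not contribute to $\mathcal M$.
\item A term $s_is_jg$ of $W$ gives $X_W\chi\in\mathfrak n$, and its $s$-derivatives have height at least two. So it replaces the factor $u$ of $\mu\cdot u$ by a factor of larger height.
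\item A term $u_iu_jg$ of $W$ has its $s$-derivatives in $\mathfrak n$. Modulo $\mathfrak n$ it acts on $\chi$ by $g(u_iX_{I_j}+u_jX_{I_i})$, which increases the height.
\end{itemize}
Heights in the range of $\flat$ are at most three, so $\mathcal M^4=0$. We take
\[
R=(1-\mathcal M+\mathcal M^2-\mathcal M^3)P,\qquad V=V_R.
\]
Then $(V(G-P))^\flat=-P$, and the error term of $G^+=G\circ\exp V$ is
\begin{equation}\label{quad}
P^+=\big(VP+G\circ\exp V-G-VG\big)^\flat.
\end{equation}

\subsection{The iteration}

Let $5\leq\rho-\sigma<\rho\leq7$. Consider the operators $\flat$, $R\mapsto\chi$, $R\mapsto\mu$ and the partial derivatives. Each has norm at most $C(\kappa\sigma)^{-A_0}$ from $\|\cdot\|_\rho$ to $\|\cdot\|_{\rho-\sigma}$, where $A_0$ depends only on $n$ and $\tau_1$. To see this, give $s,c,z$ the degrees $2,2,1$. A monomial of degree $N$ in $f$ has coefficient at most $\rho^{-N}\|f\|_\rho$. Its image is a polynomial of degree at most $N$, whose coefficients have total modulus at most $C\kappa^{-1}(1+N)^{\tau_1+1}$. Summing over the monomials gives the bound.

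Suppose that $\|G\|_\rho\leq C$ and $\|P\|_\rho\leq\varepsilon\leq1$. By these bounds, \eqref{quad} and Taylor's formula, there is $A=A(n,\tau_1)$ such that
\[
\|V\|_{\rho-\sigma}\leq C(\kappa\sigma)^{-A}\varepsilon,\qquad
\|P^+\|_{\rho-3\sigma}\leq C(\kappa\sigma)^{-A}\varepsilon^2,
\]
provided the first bound is at most $\sigma/2$. In that case $\exp V$ maps $D_{\rho-2\sigma}$ into $D_{\rho-\sigma}$, so $G^+$ obeys the same bound as $G$.

We iterate from $\rho=6$, with $\sigma_m=2^{-m}/12$ at step $m\geq0$. If $\kappa^{-A}\varepsilon_0$ is small enough, induction gives $\varepsilon_m\leq2^{-(A+2)m}\varepsilon_0$, and the proviso holds at every step. The maps $\exp V_0\circ\dots\circ\exp V_m$ stay within $C\kappa^{-A}\varepsilon_0$ of the identity on $D_5$. A subsequence converges to a map
\[
\mathcal T(s,c,z)=(\Sigma(s,c),\,c,\,Z(s,c,z))
\]
with the same bound. Here $Z$ is symplectic in $z$, because the flow of each $V_m$ moves $s$ independently of $z$ and moves $z$ by a Hamiltonian field. Moreover
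\begin{equation}\label{limit}
G\circ\mathcal T-(\nu+\eta s)\cdot u\in\mathfrak n+\C[[s,c]].
\end{equation}

We also need the low order terms. Write $O_m$ for a series of order at least $m$ when $s,c,z$ have the degrees $0,2,1$. Initially $G=(\nu+\eta s)\cdot I+O_3$. This implies $R=O_3$, $\chi=O_3$ and $\mu=O_2$, so $G^+$ has the same form. Hence $\Sigma=s+O_2$ and $Z=z+O_2$.

\subsection{End of the proof}

By \eqref{limit}, the Hamiltonian field of $G\circ\mathcal T$ is equal to $L_\nu$ on $\{s=0,\ c=I\}$. Since $L_\nu I=0$, the pair
\[
\Omega=\Omega^0\big(\nu+\eta\Sigma(0,I/r^2),\,I\big),\qquad\Phi=rZ(0,I/r^2,z/r)
\]
solves \eqref{lind} on $\{|z|<5r\}$. It lies within $C\kappa^{-A}\varepsilon_0$ of $(\Omega^0,\id)$, and more precisely $|\Phi-\id|\leq Cr\kappa^{-A}\varepsilon_0$. The mean $\langle\Phi\rangle$ satisfies this last bound too. Its inverse is therefore defined on $\{|z|<4r\}$ and satisfies it there. The normalized solution \eqref{renorm} then obeys the estimate of Lemma \ref{kam}. By Lemma \ref{formal}, its Taylor series is the Lindstedt series. \qed

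\end{document}
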